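\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathfrak d}\newcommand{\ve}{\varepsilon}
\newcommand{\hh}{\hat h}\newcommand{\tP}{\widetilde P}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\End}{End}

\title{Rational Approximation on Families of Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Waldschmidt conjectured that on a simple abelian variety of dimension $g$ and rank $r$, the rational points of canonical height at most $h$ come within $h^{-r/2g+\ve}$ of every point of the real identity component. We prove this on average in every family over $\Q(t_1,\dots,t_q)$ without isotrivial factor, with $r$ the generic rank. Given a box of integer parameters, at each sufficiently large height the conjectured bound holds outside a power-saving proportion of the fibres. For $100\%$ of the fibres we deduce theorems of Dirichlet and Jarn\'ik type with exponents within $\ve$ of optimal, and Mazur's conjecture on the real density of rational points.
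\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Intrinsic Diophantine approximation asks how quickly the rational points of a variety, ordered by height, fill up its real locus. For the sphere $S^n$, Kleinbock and Merrill \cite{KM} proved the following.
\begin{itemize}
\item Every point is within $C/q$ of infinitely many rational points $\mathbf p/q\in S^n$.
\item For almost every point the exponent of $q$ cannot be improved.
\item The points approximable with exponent $\tau\ge1$ form a set of Hausdorff dimension $n/\tau$.
\end{itemize}
So the rational points are as dense as their number allows. The case of quadrics is settled in \cite{FKMS}, and homogeneous varieties of semisimple groups are treated in \cite{GGN}. These works rest on mixing or on a spectral gap, and neither is available for commutative groups.

Our subject is an abelian variety $A$ over $\Q$, of dimension $g$. Fix a canonical height $\hh$ and a flat metric on the identity component $A(\R)^0$. For a subgroup $\Gamma\subset A(\Q)$ put
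\[
\rho_\Gamma(h)=\max_{\alpha\in A(\R)^0}\ \min\{\dist(\alpha,Q): Q\in\Gamma\cap A(\R)^0,\ \hh(Q)\le h\}.
\]
Call $\alpha\in A(\R)^0$ \emph{$\tau$-approximable by $\Gamma$} if $\dist(\alpha,Q)<\hh(Q)^{-\tau}$ for infinitely many $Q\in\Gamma\cap A(\R)^0$. A group of rank $r$ has $O(h^{r/2})$ points of height at most $h$, so $\rho_\Gamma(h)\gg h^{-r/2g}$. For $A$ simple and $\Gamma=A(\Q)$ of rank $r\geq1$, there are three conjectures, each implying the next.
\begin{itemize}
\item Waldschmidt \cite[Conjecture 1.1]{W99}: $\rho_\Gamma(h)\le h^{-r/2g+\ve}$ for all large $h$.
\item Fishman, Lambert, Merrill and Simmons \cite{FLMS}: every $\alpha\in A(\R)^0$ is $(r/2g-\ve)$-approximable by $\Gamma$.
\item Mazur \cite{Maz}: the closure of $\Gamma$ contains $A(\R)^0$.
\end{itemize}

Waldschmidt \cite{W94} proved the last of these when $r\ge g^2-g+1$. In \cite{W99} he gave measures of density, which are far from the conjectured one. The second conjecture is proved in \cite{FLMS} for elliptic curves of rank one. The same paper shows that the first amounts to a certain matrix of abelian logarithms not being very well approximable. A sharp exponent was recently obtained for $\pi$ \cite{Pi}, but we know of no such result for these matrices.

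\subsection{Statement of results}
Let $\cA$ be an abelian variety over $K=\Q(t_1,\dots,t_q)$. We assume throughout that $\cA$ has \emph{no isotrivial factor}: no nonzero abelian subvariety of $\cA_{\overline K}$ can be defined over $\overline\Q$. Put
\[
\kappa=\min_{\mathcal B}\ \frac{\rank\mathcal B(K)}{2\dim\mathcal B},
\]
where $\mathcal B$ runs over the simple factors of $\cA$. Thus $\kappa=r/2g$ when $\cA$ is simple, of dimension $g$ and rank $r$. We also assume that $\kappa>0$, which means that $\cA(K)$ is Zariski dense.

Write $A_t$ for the fibre at $t\in\Z^q$ and $\Gamma_t\subset A_t(\Q)$ for the specialization of $\cA(K)$. Fix weights $w_1,\dots,w_q\ge1$, and order the parameters by the boxes
\[
B(T)=\{t\in\Z^q: |t_l|\le T^{w_l}\text{ for all }l\}.
\]
Parameters at which the family degenerates are counted as exceptions. Our main result is the following.

\begin{Thm}\label{density}
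For every $\ve>0$ there are $c,C>0$ with the following property. For every $T\ge1$ and every $h\ge h_0(T,\ve)$, one has
\begin{equation}\label{wald}
\rho_{\Gamma_t}(h)\le h^{-\kappa+\ve}
\end{equation}
for all but at most $CT^{-c}\,\#B(T)$ of the parameters $t\in B(T)$.
\end{Thm}

The exponent $\kappa$ is best possible. Note that the finite set $B(T)$ stays fixed while $h\to\infty$, so the statement cannot be read off from a theorem about almost every real $t$. It differs from Waldschmidt's conjecture in two ways. The exceptional fibres may depend on $h$, and rational points outside $\Gamma_t$ are not used.

The first difference disappears in the analogue of Dirichlet's theorem.

\begin{Thm}\label{dirichlet}
Let $0<\ve<\kappa$. There is a set $\mathcal E_\ve\subset\Z^q$ with $\#(\mathcal E_\ve\cap B(T))\ll T^{-c}\,\#B(T)$, for some $c>0$, such that for $t\notin\mathcal E_\ve$ every point of $A_t(\R)^0$ is $(\kappa-\ve)$-approximable by $\Gamma_t$.
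\end{Thm}

As far as we know, this is new already for elliptic curves of rank two. Taking any one value of $\ve$ gives

\begin{Cor}\label{mazur}
For $100\%$ of $t\in\Z^q$, the closure of $A_t(\Q)$ is a union of connected components of $A_t(\R)$.
\end{Cor}

For simple $\cA$, rank one suffices in every dimension. For example, the corollary applies to the Jacobians of the curves $y^2=x^{2g+2}+t_1x^{2g}+\dots+t_{2g+1}$, on which the difference of the two points at infinity is a section of infinite order.

We also obtain the metric theory, up to $\ve$.

\begin{Thm}\label{jarnik}
Let $\cA$ be simple of dimension $g$, let $t\notin\mathcal E_\ve$, and let $\tau\ge\kappa$. The set of points that are $\tau$-approximable by $\Gamma_t$ has Hausdorff dimension between $g(\kappa-\ve)/\tau$ and $g\kappa/\tau$. In particular it is null when $\tau>\kappa$.
\end{Thm}

As in \cite{KM}, we translate the problem into one about small vectors in lattices. Here the lattices are governed by a differential equation, and we now describe what we need from it. Let $0\ne\Delta\in\Z[t]$ and $S=\{\Delta\ne0\}\subset\mathbb A^q$. Consider an integrable system
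\begin{equation}\label{system}
\partial Y/\partial t_l=\Omega_lY,\qquad \Delta\Omega_l\in\Mat_m(\Z[t]),\qquad 1\le l\le q.
\end{equation}
Let $Y$ be a fundamental matrix on the universal cover $\widetilde S$ of $S(\CC)$, and let $F$ consist of its first $g$ rows. The monodromy group $\Pi$ acts on $Y$ on the right. Let $G\subset\mathrm{GL}_m(\CC)$ be its Zariski closure. Taylor's formula gives
\begin{equation}\label{Phi}
\Phi(t,u):=Y(t+u)Y(t)^{-1}=\sum_\alpha \frac{Q_\alpha(t)}{\Delta(t)^{|\alpha|}}\,u^\alpha,\qquad Q_\alpha\in\Mat_m(\Q[t]).
\end{equation}
Finally, let $F_\R:S(\R)\to\Mat_{g\times n}(\R)$ be a function which is locally the product of $F$ with a constant complex $m\times n$ matrix. Our hypotheses are as follows.
\begin{itemize}
\item[(G)] The coefficients of the $Q_\alpha$ with $|\alpha|\le j$ have a common denominator $\dd_j\le C^j$ (Galochkin's condition).
\item[(H)] $F(t')\in \mathrm{GL}_g(\CC)\,F(t)\,G$ for all $t,t'\in\widetilde S$.
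\item[(D)] $F_\R$ is definable in an o-minimal structure.
\item[(R)] For every subspace $U\subset\R^n$, each component of $S(\R)$ contains a point $t$ with $\dim F_\R(t)U\ge\frac gn\dim U$.
\end{itemize}

\begin{Thm}\label{small}
Assume \textup{(G), (H), (D)} and \textup{(R)}, and let $0<\delta\le1$. There are $c,C>0$ such that for every $T\ge1$ and every $N\ge N_0(T,\delta)$, the inequalities
\begin{equation}\label{smallvec}
\|x\|\le N,\qquad \|F_\R(t)x\|\le N^{1-(1+\delta)n/g}
\end{equation}
have a solution $x\in\Z^n\smallsetminus\{0\}$ for at most $CT^{-c}\,\#B(T)$ values of $t\in B(T)\cap S$.
\end{Thm}

The proof belongs to the theory of $G$-functions of Siegel, Galochkin and Bombieri; see \cite{An89}. The classical results there concern points very close to a base point at which the solution is algebraic. We have no such base point, and we know nothing about the numbers $Y(t)$. We therefore use $k$ neighbouring exceptional parameters $t+a_i$ at once. Their fundamental matrices are $\Phi(t,a_i)Y(t)$, so they share a single unknown matrix. Eliminating it multiplies the number of conditions on an auxiliary polynomial by a power of $k$, while the $k$ small vectors save a factor exponential in $k$. This saving comes from the law of large numbers, as in Roth's theorem \cite{Ro}. We also use extra variables that make the construction stable under differentiation. That device is adapted from Chudnovsky's graded Pad\'e approximations \cite{Ch}.

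\subsection{Outline of the Paper}
In \S\ref{corr} we attach a system \eqref{system} to $\cA$, verify the four hypotheses, and show that the absence of small vectors implies density. In \S\ref{aux} we construct the auxiliary polynomial and prove the two non-vanishing statements that we need. The theorems are proved in \S\ref{proofs}, which ends with what remains open.

\section{Dense subgroups and small vectors}\label{corr}

In this section $\cA$ is simple, of dimension $g$ and rank $r\ge1$. Let $\Gamma=\ell\cA(K)$, where $\ell$ is twice the order of the torsion subgroup. This group is free of rank $r$ and stable under $\End\cA$. Its real specializations lie in $A_t(\R)^0$, because the component group is killed by $2$.

Choose $\Delta$ so that $\cA$ extends to an abelian scheme over $S$, and so that $H^1_{\rm dR}(\cA/S)$ has a basis whose first $g$ members form a basis of the invariant differentials. We are free to replace $\Delta$ by a multiple. The groups
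\[
H_t=\{(v,P)\in\Lie A_t(\CC)\times\Gamma:\ \exp v=P(t)\}
\]
form a local system $H$ of rank $m=2g+r$. It is an extension of $\Gamma$ by the period lattice $\Lambda$, and is the Betti realization of the $1$-motive $[\Gamma\to\cA]$. The period matrix of this $1$-motive has the form
\[
Y=\begin{pmatrix}Y_0&*\\0&I_r\end{pmatrix},
\]
where $Y_0$ is the period matrix of $\cA$. It satisfies the Gauss--Manin system, which is of type \eqref{system}; see \cite[\S4]{ACZ}. The first $g$ rows $F(t)$ represent the map $(v,P)\mapsto v$, whose kernel in $H_\CC$ is the Hodge filtration.

For real $t$, let $H_t^+\supset\Lambda_t^+$ be the subgroups of $H_t\supset\Lambda_t$ on which $v$ is real. Their ranks are $n=g+r$ and $g$. Apply Hardt's triviality theorem \cite[Ch.~9]{vdD} and shrink $S$. Then on each component of $S(\R)$, a basis of $H^+$ is given by semialgebraic families of paths in $A_t(\R)$. Let $F_\R(t)$ be the matrix of $F(t)$ restricted to $H_t^+$, in this basis.

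\begin{Prop}\label{hyp}
These data satisfy \textup{(G), (H), (D)} and \textup{(R)}.
\end{Prop}

Before the proof we record a remark that holds for any system \eqref{system}. Since $\Phi(t,u)^{-1}=\Phi(t+u,-u)$, we have
\begin{equation}\label{inverse}
\text{coefficient of }u^\alpha\text{ in }\Phi(t,u)^{\pm1}\ \in\ \dd_j^{-1}\Delta^{-|\alpha|}\Mat_m(\Z[t])\qquad(|\alpha|\le j).
\end{equation}

\begin{proof}
(G) The Gauss--Manin connection of a smooth projective family over a number field has finite size, that is, it satisfies (G). See \cite[Ch.~IV--V]{An89} for one variable and \cite{AB,DV} for several. This covers the block $\Phi_0$ of $\Phi$ that comes from $Y_0$. If $\Omega_l'$ is the upper right block of $\Omega_l$, then the upper right block of $\Phi$ is
\[
\Phi_0(t,u)\int_0^1\Phi_0(t,su)^{-1}\sum_l u_l\,\Omega'_l(t+su)\,ds .
\]
By \eqref{inverse}, in degrees up to $j$ it needs only the square of the denominator for $\Phi_0$, multiplied by $\operatorname{lcm}(1,\dots,j)\le3^j$.

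(H) For an admissible variation of mixed Hodge structures, the image of the period map on $\widetilde S$ lies in one orbit of the algebraic monodromy group. This is a consequence of Andr\'e's normality theorem \cite[Theorem 1]{An92}; see \cite{GK}, where it is stated after Theorem 1.1. So the subspaces $\ker F(t)$ lie in one $G$-orbit, which is (H).

(D) The entries of $F_\R$ are integrals of semialgebraic functions that depend on parameters. By \cite{CLR} they are definable in $\R_{\rm an,exp}$.

(R) Let $\mathbb D=\End\cA\otimes\Q$. This is a division algebra, and it acts on $H_\Q$ and on $H_\Q^+$. We use the following theorem of Andr\'e \cite[Proposition 1 and Theorem 3]{An92}. Suppose that a section of an abelian scheme without isotrivial factor generates a Zariski dense subgroup. Then the elements of the algebraic monodromy group that fix the periods translate its logarithm by all vectors of the complexified period lattice. A $\mathbb D$-basis of $\Gamma_\Q$ chosen in $\Gamma$ gives such a section of a power of $\cA$. Therefore
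\begin{equation}\label{andre}
1+\varphi\in G\quad\text{for every $\mathbb D$-linear map }\varphi:H_\CC/\Lambda_\CC\to\Lambda_\CC .
\end{equation}

Fix $t\in S(\R)$ and a subspace $U\subset H_\R^+$. Choose a $\mathbb D$-basis $e_1,\dots,e_a$ of $H^+_\Q$ whose first $b$ members span $\Lambda^+_\Q$, so that $b/a=g/n$. Let $U_j$ be the intersection of $U$ with the $\mathbb D_\R$-span of $e_j,\dots,e_a$. Let $I$ be a set of $b$ indices for which the numbers $\dim U_j/U_{j+1}$ are largest. Projection to the coordinates in $I$ gives a $\mathbb D$-linear map $\pi:H_\R^+\to\mathbb D_\R^b\cong\Lambda_\R^+$ with
\[
\dim\pi(U)\ge\sum_{j\in I}\dim U_j/U_{j+1}\ge\tfrac gn\dim U.
\]
Perturb $\pi$ slightly and compose it with an automorphism of $\Lambda_\R^+$. This keeps the lower bound and makes $\pi$ the identity on $\Lambda_\R^+$.

The map $\pi_t=(F(t)|_{\Lambda_\R^+})^{-1}F(t)$ on $H_\R^+$ is also $\mathbb D$-linear and the identity on $\Lambda_\R^+$. So \eqref{andre} applies to $\varphi=\pi-\pi_t$, and $F(t)(1+\varphi)=F(t)\pi$ on $H_\R^+$. Thus $\dim F(t)\gamma U\ge\frac gn\dim U$ for some $\gamma\in G$. The condition is Zariski open, so it holds for some $\gamma\in\Pi$. Hence a minor of $F|_U$ of the required size is a nonzero holomorphic function on $\widetilde S$. It cannot vanish at all real points near $t$.
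\end{proof}

\begin{Lemma}\label{cover}
Let $t\in\Z^q\cap S$, and suppose that \eqref{smallvec} has no nonzero integer solution. Then for every $\alpha\in A_t(\R)^0$ there is $Q\in\Gamma_t$ with
\[
\hh(Q)\ll_t N^{2+2\delta n},\qquad \dist(\alpha,Q)\ll_t N^{-r/g+\delta n}.
\]
\end{Lemma}

\begin{proof}
The symmetric convex body $\mathcal K\subset\R^n$ defined by \eqref{smallvec} has volume $\gg_t N^{-\delta n}$, and its first minimum is at least $1$. By Minkowski's second theorem its last minimum is $\ll_t N^{\delta n}$. So the integer translates of $C_tN^{\delta n}\mathcal K$ cover $\R^n$.

Write $\alpha=\exp F_\R(t)z$ with $z\in\R^n$ bounded. Choose $x\in\Z^n$ with $x-z\in C_tN^{\delta n}\mathcal K$, and put $Q=\exp F_\R(t)x$. The distance bound is immediate. The height bound holds because $\hh(Q)$ is a quadratic form in $x$.
\end{proof}

\section{The auxiliary polynomial}\label{aux}

We return to a general system satisfying (G) and (H). Put
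\[
\theta=\frac gn,\qquad \sigma=\theta\,\frac{1+\delta/2}{1+\delta}<\theta .
\]
Fix $d\le n$ such that $f:=\lceil\theta d\rceil$ is smaller than $d$. Later $d$ will be the dimension of the space spanned by the small vectors.

Let $k$ be a multiple of $d$, and let $V$ be the space of $\mathrm{SL}_d$-invariant multilinear forms on $(\CC^d)^k$. It is spanned by products of $k/d$ determinants. As a representation of the symmetric group $\mathfrak S_k$ it is irreducible, with rectangular diagram of $d$ rows \cite[Lectures 4 and 6]{FH}. The hook length formula and Stirling's formula give
\begin{equation}\label{dimV}
\dim V=k!\prod_{j=0}^{d-1}\frac{j!}{(k/d+j)!}\gg d^kk^{-d^2}.
\end{equation}

For $\beta\in\Mat_{f\times d}$, let $\beta'$ be the matrix of its first $f$ columns. Regard $\CC^f$ as the span of $e_1,\dots,e_f$ in $\CC^d$, and put
\[
v_j(\beta)=e_j\quad(j\le f),\qquad
v_j(\beta)=\det(\beta')\,e_j-\operatorname{adj}(\beta')\,\beta e_j\quad(j>f).
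\]
These are polynomials in $\beta$ of degree at most $f$. They form a basis of $\CC^d$ when $\det\beta'\ne0$, and $\beta v_j(\beta)=0$ for $j>f$.

Call $J=(j_1,\dots,j_k)\in\{1,\dots,d\}^k$ \emph{light} if fewer than $\sigma k$ of its entries are at most $f$. Since $f/d\ge\theta$, Hoeffding's inequality gives
\begin{equation}\label{light}
\#\{J\text{ light}\}\le d^k\exp\bigl(-2(\theta-\sigma)^2k\bigr).
\end{equation}
We abbreviate $(v_{j_1}(\beta_1),\dots,v_{j_k}(\beta_k))$ to $v_J(\beta_1,\dots,\beta_k)$.

Let $O\subset\Mat_{f\times m}(\CC)$ be the Zariski closure of
\[
\{\gamma F(t):\ \gamma\in\Mat_{f\times g}(\CC),\ t\in\widetilde S\}.
\]
It is stable under $\Pi$, so $O_t:=O\,Y(t)^{-1}$ depends only on $t\in S(\CC)$. Let $R_D$ be the space of polynomials of degree at most $D$ on $\Mat_{f\times m}$, and put $\chi(D)=\dim R_D|_O=\dim R_D|_{O_t}$.

\begin{Lemma}\label{functionals}
For each $D$ there are $\chi(D)$ monomials in $R_D$, and $\chi(D)$ linear functionals on $R_D$ with coefficients in $\Z[t]$, with the following property. For $t$ outside a hypersurface defined over $\Q$, the monomials form a basis of $R_D|_{O_t}$ and the functionals form a basis of its dual.
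\end{Lemma}

\begin{proof}
A polynomial $p$ vanishes on $O_t$ if and only if $p\bigl(\gamma F(t+u)Y(t)^{-1}\bigr)$ is zero as a power series in $\gamma$ and $u$. By \eqref{Phi} this is a system of linear equations for $p$ with coefficients in $\Q[t,1/\Delta]$. It has rank $\chi(D)$ at every $t\in S(\CC)$. Choose a nonzero minor of that size and clear denominators.
\end{proof}

Our polynomial will take values in $V$. Its variables are $t\in\CC^q$, a scalar $y$, a tuple $a=(a_1,\dots,a_k)\in(\CC^q)^k$, and matrices $c_1,\dots,c_k\in\Mat_{f\times m}$. If $P$ has degree at most $D$ in each $c_i$, we define
\[
\tP(t,y,a)\in E:=(R_D|_O)^{\otimes k}\otimes V
\]
to be the following $V$-valued function of $b=(b_1,\dots,b_k)\in O^k$:
\begin{equation}\label{tilde}
\tP(t,y,a)(b)=P\bigl(t,y,a;\ b_1Y(t+ya_1)^{-1},\dots,b_kY(t+ya_k)^{-1}\bigr).
\end{equation}

\begin{Prop}\label{siegel}
Let $0<\lambda<1$, and let $k$ be large in terms of $\lambda$, $\delta$ and the system. There are constants $D,C$ and a nonzero multiple $\Delta_*\in\Z[t]$ of $\Delta$ such that, for every large integer $M$, there is a polynomial $P$ with the following properties.
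\begin{enumerate}
\item It has degree at most $\lambda M$ in $y$ and in each $t_l$, at most $CM$ in $a$, and at most $D$ in each $c_i$. Its coefficients are forms in $V$ with integer coefficients of size at most $C^M$.
\item $\tP(t,1,a)$ is not identically zero.
\item Let $\Delta_*(t)\ne0$, and use one branch of $Y$ near $t$ in \eqref{tilde}. For all $a$, all $b\in O^k$, all $Z\in\Mat_{m\times d}(\CC)$ and all light $J$, the function
\[
y\mapsto\tP(t,y,a)(b)\bigl(v_J(b_1Z,\dots,b_kZ)\bigr)
\]
vanishes to order at least $M$ at $y=0$.
\end{enumerate}
\end{Prop}

\begin{proof}
The function $\chi$ is eventually a polynomial, so we can choose $D$ with $\chi(D+f)^k\le2\chi(D)^k$. Let $\Delta_*$ vanish on the hypersurfaces of Lemma \ref{functionals} for the degrees $D$ and $D+f$. Put $M_1=2qkM$.

We look for $P$ of degree at most $\lambda M$ in $y$ and in each $t_l$, and of degree less than $M_1$ in each coordinate of $a$. In each $c_i$ we allow only the $\chi(D)$ monomials of Lemma \ref{functionals}. In a basis of $V$ made of integer forms, the number of unknown coefficients is at least
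\begin{equation}\label{unknowns}
\dim V\cdot\chi(D)^k\,(\lambda M)^{q+1}M_1^{qk}.
\end{equation}

For each light $J$ consider
\begin{equation}\label{series}
P(t,y,a;c)\bigl(v_J(c_1\Phi(t,ya_1)Z,\dots,c_k\Phi(t,ya_k)Z)\bigr).
\end{equation}
This is a polynomial in $Z$ with at most $(fk+1)^{md}$ coefficients. Each coefficient has degree at most $D+f$ in each $c_i$. In the variable $c_i$, apply to it one of the functionals of Lemma \ref{functionals} for the degree $D+f$, taken at the point $t+ya_i$. There are $\chi(D+f)^k$ ways to do this for all $i$. We require each resulting power series in $y$ to be divisible by $y^M$.

To count the equations, note that $P_\alpha:=\alpha!\,Q_\alpha$ satisfies
\[
P_{\alpha+e_l}=\Delta\,\partial_lP_\alpha-|\alpha|(\partial_l\Delta)P_\alpha+P_\alpha\,\Delta\Omega_l .
\]
So $Q_\alpha$ and $\Delta^{|\alpha|}$ have degree at most $C_0|\alpha|$ and coefficients at most $C_0^{|\alpha|}$, where $C_0$ depends only on the system. For $j<M$, multiply the coefficient of $y^j$ in one of our series by $\Delta(t)^j$. The result is a polynomial of degree at most $(C_0+1)M+O(1)$ in each $t_l$, and at most $M_1+M+O(1)$ in each coordinate of $a$. The terms $O(1)$ do not depend on $M$. For large $M$ the number of linear equations is therefore at most
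\[
\#\{J\text{ light}\}\,(fk+1)^{md}\,\chi(D+f)^k\cdot M\,\bigl((C_0+2)M\bigr)^q\,(M_1+2M)^{qk}.
\]
We have $(1+2M/M_1)^{qk}<3$. By \eqref{dimV} and \eqref{light}, the ratio of this number to \eqref{unknowns} is
\[
\ll\lambda^{-q-1}\,k^{d^2}\,(fk+1)^{md}\exp\bigl(-2(\theta-\sigma)^2k\bigr),
\]
with an implied constant independent of $k$. It is at most $1/2$ for large $k$. After multiplication by $\dd_M^{fk}$, the equations have integer coefficients of size at most $C^M$, by (G). Siegel's lemma now gives a nonzero solution $P$ satisfying (1).

To check (3), put $c_i=b_iY(t+ya_i)^{-1}\in O_{t+ya_i}$. Then
\[
b_iZ=c_i\,\Phi(t,ya_i)\,Y(t)Z .
\]
So the function in (3) is \eqref{series}, with $Y(t)Z$ in place of $Z$, evaluated at this $c$. Evaluation at $c_i$ is a combination of the functionals at $t+ya_i$, with coefficients holomorphic near $y=0$. This proves (3).

Finally, divide $P$ by the largest power of $y-1$ that divides it. This preserves (3), and it preserves (1) with a larger $C$. Now $P(t,1,a;c)$ is a nonzero combination of the chosen monomials. These are independent on $\prod_iO_{t+a_i}$ for generic $(t,a)$, and (2) follows.
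\end{proof}

The points $t,t+a_1,\dots,t+a_k$ are independent variables. So $\tP(t,1,a)$ is a holomorphic map from $\CC^q\times\widetilde S^k$ to $E$. Let $\cN\neq0$ be the span of its values, which is also the span of its values on any nonempty open set. Moving $t+a_i$ around a loop acts on $b_i$ by an element of $\Pi$. Hence
\begin{equation}\label{stable}
\cN\text{ is stable under }\Pi^k.
\end{equation}

\begin{Lemma}\label{nonzero}
Let $s_1,\dots,s_k\in\widetilde S$, and let $z_1,\dots,z_k\in\CC^d$ be vectors any $d$ of which are independent. After the pairs $(s_i,z_i)$ are suitably reordered, there is $p\in\cN$ such that
\[
p\bigl(\gamma_1F(s_1),\dots,\gamma_kF(s_k)\bigr)(z_1,\dots,z_k)
\]
is a nonzero polynomial in $\gamma_1,\dots,\gamma_k\in\Mat_{f\times g}$.
\end{Lemma}

\begin{proof}
Choose $p\in\cN$ and $b\in O^k$ with $p(b)\ne0$. By irreducibility, the $\mathfrak S_k$-translates of $p(b)$ span $V$. A product of determinants does not vanish at $z$. So after reordering we have $p(b)(z)\ne0$.

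By (H), each set $\Mat_{f\times g}(\CC)F(s_i)\Pi$ is Zariski dense in $O$. We may therefore assume that $b_i=\gamma_iF(s_i)\pi_i$ with $\pi_i\in\Pi$. By \eqref{stable}, the $\pi_i$ can be absorbed into $p$.
\end{proof}

\begin{Lemma}\label{mult}
There is a nonzero polynomial $\Xi(t,a)$ of degree $O(M)$ with the following property. For every linear functional $\ell$ on $E$ that is nonzero on $\cN$,
\[
\ord\,\ell\bigl(\tP(t,1,a)\bigr)\le\ord\,\Xi+\dim E
\]
at every point with $\prod_i\Delta_*(t+a_i)\ne0$. Here $\ord$ is the order of vanishing in the variables $(t,a)$.
\end{Lemma}

\begin{proof}
Set $y=1$ and $\mu=\dim\cN$. The coordinates of $\tP$ in a basis of $\cN$ are linearly independent functions. So some generalized Wronskian
\[
W=\det\nolimits_{\cN}\bigl(\partial^{\alpha_1}\tP,\dots,\partial^{\alpha_\mu}\tP\bigr),\qquad|\alpha_j|<\mu,
\]
is not identically zero. Taking $\ell$ as one of the coordinates shows that $\ord W\ge\ord\ell(\tP)-\mu$.

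By \eqref{system}, $\partial^\alpha\tP$ is obtained through \eqref{tilde} from a polynomial in $c$ of degree at most $D$ in each $c_i$. Its coefficients, multiplied by $\prod_i\Delta(t+a_i)^{|\alpha|}$, are polynomials in $(t,a)$ of degree $O(M)$. Apply the functionals of Lemma \ref{functionals} for the degree $D$ at the points $t+a_i$. We obtain vectors $u_j$ whose entries are polynomials of degree $O(M)$, with
\[
u_j=\Theta\,\partial^{\alpha_j}\tP\qquad(1\le j\le\mu).
\]
Here $\Theta$ is a matrix that is holomorphic and invertible wherever $\prod_i\Delta_*(t+a_i)\ne0$. Hence $u_1\wedge\dots\wedge u_\mu$ equals $W$ times a holomorphic vector without zeros. Any nonzero coordinate of this exterior product serves as $\Xi$.
\end{proof}

\section{Proofs of Theorems \ref{density}, \ref{dirichlet}, \ref{jarnik}, and \ref{small}}\label{proofs}

\subsection{Small vectors}
We need one combinatorial remark.

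\begin{Lemma}\label{ramsey}
Given $n$ and $k'\ge n$, there is $k_1$ with the following property. Any list of $k_1$ nonzero vectors in $\Q^n$ has a sublist of length $k'$, spanning a subspace of some dimension $d$, in which any $d$ vectors are independent.
\end{Lemma}

\begin{proof}
This is clear for $n=1$. In general, take a maximal sublist in which any $n$ or fewer vectors are independent. If its length is at least $k'$, we are done. Otherwise every vector of the list lies in one of at most $2^{k'}$ proper subspaces spanned by members of the sublist. Apply induction to the subspace that contains the most vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
We first choose the parameters. Put
\[
w=\sum_lw_l,\qquad \lambda=\frac{\delta}{12(w+4)}.
\]
Fix a multiple $k$ of $n!$ for which Proposition \ref{siegel} holds for every $d\le n$ with $\lceil\theta d\rceil<d$. Use one $\Delta_*$ for all these $d$. Let $k_0$ be the number of minors of all sizes of a $g\times n$ matrix, and let $k_1$ be given by Lemma \ref{ramsey} for $k'=k+k_0$. Below, $C$ denotes constants independent of $T$ and $N$. We may assume that $T$ is large. Put
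\[
X=\lfloor T^\eta\rfloor,\qquad M=\lceil6k\log N/\log T\rceil,
\]
where $0<\eta\le1/10$ is a constant that is small in terms of the previous choices. For each $d$ as above, let $P_d$ and $\Xi_d$ be the polynomials of \S\ref{aux} for this $M$.

\medskip\noindent\emph{Step 1: most clusters are good.}
A \emph{cluster} is a tuple $(t,a_1,\dots,a_{k_1})$ with $t\in B(T)$ and $a_i\in\{1,\dots,X\}^q$. Its \emph{points} are $s_i=t+a_i$. Call the cluster \emph{good} if the following conditions hold.
\begin{itemize}
\item[(a)] $\Delta_*$ has no zero in the closed complex polydisc of radius $T^{1/2}$ about $t$.
\item[(b)] For every subspace $U\subset\R^n$, there are fewer than $k_0$ indices $i$ with $\dim F_\R(s_i)U<\theta\dim U$.
\item[(c)] For all $d$ and all distinct $i_1,\dots,i_k$, in any order, $\Xi_d$ vanishes to order at most $MX^{-1/2}$ at $(t,a_{i_1},\dots,a_{i_k})$.
\end{itemize}
We claim that the proportion of clusters that are not good is $O(X^{-1/2})$, uniformly in large $N$.

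Let $\|\Delta_*\|$ be the maximum of $|\Delta_*|$ on the real box $\prod_l[-T^{w_l},T^{w_l}]$. If (a) fails, then rescaling the box to $[-1,1]^q$ shows that $|\Delta_*|\ll T^{-1/2}\|\Delta_*\|$ on the unit cube about $t$. By the Remez inequality \cite{BG}, this happens for a proportion $O(T^{-c_0})$ of the $t$, for some $c_0>0$. We take $\eta\le c_0$.

Suppose that (a) holds. Then the $s_i$ lie in one component $\mathcal C$ of $S(\R)$. Let $\psi_1,\dots,\psi_\mu$, with $\mu\le k_0$, be a basis of the real span of the minors of $F_\R$ on $\mathcal C$. The function $\det(\psi_j(s_i))$ on $\mathcal C^\mu$ is analytic, definable and not identically zero. By cell decomposition \cite[Ch.~3]{vdD}, its zero set is a finite union of cells, on each of which some coordinate is a function of the others. So, outside a proportion $O(1/X)$ of the choices of the $a_i$, this determinant is nonzero for every choice of $\mu$ indices. In that case no nonzero combination of the $\psi_j$ vanishes at $s_i$ for $\mu$ indices $i$. By (R) and the Cauchy--Binet formula, some minor of $F_\R|_U$ of size $\lceil\theta\dim U\rceil$ is such a combination when $U\neq0$. This gives (b).

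A nonzero polynomial of degree $L$ has average order of vanishing at most $L/X$ on a cubical grid of side $X$. This is the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. Cover $B(T)$ by cubes of side $X$, and recall that $\deg\Xi_d=O(M)$. By Markov's inequality, (c) fails for a proportion $O(X^{-1/2})$ of the clusters. This proves the claim.

\medskip
Call a parameter in $B(T)\cap S$ \emph{exceptional} if \eqref{smallvec} has a nonzero integer solution, and let $\varrho$ be the proportion of exceptional parameters in $B(T)$. For random $t\in B(T)$ and $a\in\{1,\dots,X\}^q$, the point $t+a$ is exceptional with probability $\varrho'\ge\varrho-O(X/T)$. By Jensen's inequality, a proportion at least $\varrho'^{\,k_1}$ of the clusters have only exceptional points. We will show that none of these clusters is good when $N\ge N_0(T,\delta)$. It follows that $\varrho\ll X^{-1/(2k_1)}$, which proves the theorem.

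Suppose the contrary, for a fixed $T$ and a sequence of $N\to\infty$. There are finitely many clusters, so we may assume that the same one occurs for every $N$. We pass to further subsequences freely. From now on implied constants may depend on $T$ and on the sequence, but not on $N$.

\medskip\noindent\emph{Step 2: a nonzero holomorphic function.}
Let $x_i$ solve \eqref{smallvec} at $s_i$. By Lemma \ref{ramsey}, some $k+k_0$ of the $x_i$ span a subspace $U_N\subset\R^n$ of dimension $d$, with any $d$ of them independent. We may assume that $d$ and the indices are fixed, and that $U_N$ converges to a subspace $U$. By (b), we can keep $k$ of the indices, say $1,\dots,k$, for which $\dim F_\R(s_i)U\ge f:=\lceil\theta d\rceil$.

If $f=d$, then $F_\R(s_1)$ is injective on $U$. This gives $1\le\|x_1\|\ll\|F_\R(s_1)x_1\|\to0$, which is absurd. So $f<d$, and we use $P=P_d$.

Choose an isometry $\iota:\R^d\to U$ such that the first $f$ columns of each $F_\R(s_i)\iota$ are independent; a generic isometry has this property. Choose isometries $\iota_N:\R^d\to U_N$ that tend to $\iota$, and write $x_i=\iota_Nz_i$. By (a), we can fix a branch of $Y$ on the polydisc about $t$. On the real part of the polydisc we have $F_\R=FZ_0$ for a constant matrix $Z_0$.

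Reorder the indices as in Lemma \ref{nonzero}, and multiply the polynomial of that lemma by $\prod_i\det(\gamma_iF_\R(s_i)\iota)'$. The product is nonzero and has degree at most $D+f$ in each $\gamma_i$. So it is nonzero at some matrices $\gamma_i$ with entries in $\{0,\dots,D+f\}$. We may assume that the ordering and the $\gamma_i$ do not depend on $N$. Put
\[
b_i=\gamma_iF(s_i),\qquad \beta_i=b_iZ_0\iota_N=\gamma_iF_\R(s_i)\iota_N,
\]
and define
\[
\phi(t',a')=\tP(t',1,a')(b)(z_1,\dots,z_k).
\]
The functional $p\mapsto p(b)(z)$ is nonzero on $\cN$. By Lemma \ref{mult} and (c), the function $\phi$ has a nonzero Taylor coefficient $\phi_*$ at $(t,a_1,\dots,a_k)$, of some order
\[
j\le MX^{-1/2}+C .
\]

\medskip\noindent\emph{Step 3: the lower bound.}
Under $\mathrm{GL}_d$, the forms in $V$ transform by the $(k/d)$th power of the determinant. Let $\varpi\ge1$ be the covolume of $U_N\cap\Z^n$. Writing the $x_i$ in a basis of this lattice shows that $p(z_1,\dots,z_k)\in\varpi^{k/d}\Z$ for every $p\in V$ with integer coefficients.

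The matrix substituted for $c_i$ in $\phi$ is
\[
b_iY(t'+a_i')^{-1}=(\gamma_i\ \ 0)\,\Phi(s_i,\,t'+a_i'-s_i)^{-1}.
\]
By \eqref{inverse} and Proposition \ref{siegel}(1), it follows that
\[
\dd_j^{Dk}\prod_{i\le k}\Delta(s_i)^j\cdot\phi_*\in\varpi^{k/d}\Z\smallsetminus\{0\}.
\]
Hence $|\phi_*|\ge T^{-Cj}$. Since $T$ is large we have $CX^{-1/2}\le\lambda$, and so
\begin{equation}\label{lower}
|\phi_*|\gg T^{-\lambda M}.
\end{equation}

\medskip\noindent\emph{Step 4: the upper bound.}
Let $(t',a')$ lie in the closed unit polydisc about $(t,a_1,\dots,a_k)$, and let $|y|\le T^{1/3}$. Then the points $t'+ya_i'$ lie in the polydisc of (a), on which $Y^{-1}$ is bounded. By Proposition \ref{siegel}(1),
\begin{equation}\label{size}
\|\tP(t',y,a')(b)\|\ll(CX)^{CM}\,T^{(w+1)\lambda M}\le T^{(w+2)\lambda M}.
\end{equation}
The last inequality holds for large $T$ as soon as $C\eta<\lambda$, and this is our final condition on $\eta$.

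Write $z_i=\sum_\nu\xi_{i\nu}v_\nu(\beta_i)$. The matrices $\beta_i$ converge as $N\to\infty$, and $\det\beta_i'$ has a nonzero limit. So $\xi_{i\nu}\ll N$ for all $\nu$. Moreover
\[
\beta_i'\,(\xi_{i1},\dots,\xi_{if})^{\mathsf T}=\beta_iz_i=\gamma_iF_\R(s_i)x_i ,
\]
so $\xi_{i\nu}\ll N^{1-(1+\delta)/\theta}$ for $\nu\le f$. By multilinearity,
\[
\phi(t',a')=\sum_J\xi_J\;\tP(t',1,a')(b)\bigl(v_J(\beta_1,\dots,\beta_k)\bigr),\qquad\xi_J=\prod_i\xi_{ij_i}.
\]

If $J$ is not light, then $\xi_J\ll N^{k-\sigma k(1+\delta)/\theta}=N^{-\delta k/2}$. If $J$ is light, we have only $\xi_J\ll N^k$. In that case Proposition \ref{siegel}(3) applies with $Z=Z_0\iota_N$, and Schwarz's lemma on the disc $|y|\le T^{1/3}$ improves \eqref{size} at $y=1$ by a factor $T^{-M/3}$. Since $N^k\asymp T^{M/6}$, Cauchy's inequality gives
\[
|\phi_*|\ll T^{(w+2)\lambda M}\bigl(N^{-\delta k/2}+N^kT^{-M/3}\bigr)\ll T^{((w+2)\lambda-\delta/12)M}=T^{-2\lambda M}.
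\]
This contradicts \eqref{lower} as $M\to\infty$.
\end{proof}

\subsection{Waldschmidt's bound}

\begin{proof}[Proof of Theorem \ref{density}]
The parameters on a fixed hypersurface make up a proportion $O(1/T)$ of $B(T)$, so they may be ignored.

Suppose first that $\cA$ is simple. Choose $0<\delta<1/(2n)$ so small that
\[
\bigl(\tfrac12-\delta n\bigr)\bigl(-\tfrac rg+\delta n\bigr)<-\kappa+\ve,
\]
and put $N=h^{1/2-\delta n}$. Then $N^{2+2\delta n}=o(h)$ and $N^{-r/g+\delta n}=o(h^{-\kappa+\ve})$. By Proposition \ref{hyp} and Theorem \ref{small}, Lemma \ref{cover} applies to all but a proportion $O(T^{-c})$ of the parameters. Its implied constants are bounded on the finite set $B(T)\cap S$. So \eqref{wald} holds for these parameters once $h$ is large.

In general, choose an isogeny $\prod_j\mathcal B_j\to\cA$ over $K$ with each $\mathcal B_j$ simple. Outside a hypersurface it specializes to an isogeny. That isogeny is surjective on real identity components, and it increases distances and heights by bounded factors. Now apply the simple case to each $\mathcal B_j$, with $\ve/2$ in place of $\ve$ and $h/\log h$ in place of $h$.
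\end{proof}

\subsection{Dirichlet's Theorem and Mazur's conjecture}

\begin{proof}[Proof of Theorem \ref{dirichlet} and Corollary \ref{mazur}]
Let $\mathcal E_\ve$ consist of the degenerate parameters, together with those $t$ for which $\rho_{\Gamma_t}(h)>h^{-\kappa+\ve/2}$ for all large $h$. The set $\mathcal E_\ve\cap B(T)$ is finite. So there is a single $h\ge h_0(T,\ve/2)$ at which all its members are exceptions in Theorem \ref{density}. This gives the bound on its size.

Let $t\notin\mathcal E_\ve$ and $\alpha\in A_t(\R)^0$. There are arbitrarily large $h$ with $\rho_{\Gamma_t}(h)\le h^{-\kappa+\ve/2}$. For such an $h$, approximate a point at distance $2h^{-\kappa+\ve/2}$ from $\alpha$. This gives $Q\in\Gamma_t$ with $\hh(Q)\le h$ and
\[
0<\dist(\alpha,Q)\le3h^{-\kappa+\ve/2}<h^{-\kappa+\ve}\le\hh(Q)^{-\kappa+\ve}.
\]
The distances are positive and tend to zero, so infinitely many $Q$ occur.

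In particular, the closure of $A_t(\Q)$ is a subgroup of $A_t(\R)$ that contains $A_t(\R)^0$. This proves the corollary.
\end{proof}

\subsection{Jarn\'ik's Theorem}

\begin{proof}[Proof of Theorem \ref{jarnik}]
The group $\Gamma_t$ has $O(h^{g\kappa})$ points of height at most $h$. So $\sum_Q\hh(Q)^{-\tau s}$, taken over its points of infinite order, converges for $s>g\kappa/\tau$. This gives the upper bound.

Put $s=g(\kappa-\ve)/\tau$. By Theorem \ref{dirichlet}, the balls with centres $Q$ and radii $(\hh(Q)^{-\tau})^{s/g}$ cover every point of $A_t(\R)^0$ infinitely often. By the mass transference principle \cite{BV}, the limsup of the balls with the same centres and radii $\hh(Q)^{-\tau}$ has infinite $s$-dimensional Hausdorff measure. This gives the lower bound.
\end{proof}

\subsection{Further developments}
The theorems also hold for rational parameters ordered by height. To see this, pull $\cA$ back along $(t_0,\dots,t_q)\mapsto(t_1/t_0,\dots,t_q/t_0)$, and use the fact that primitive vectors have positive density.

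We have not proved Waldschmidt's conjecture for any individual fibre, and we cannot take $\ve=0$ in Theorem \ref{dirichlet}. The proof shows that many neighbouring fibres cannot have small vectors at the same scale. It does not prevent each fibre from having them along its own sparse sequence of scales. Hypotheses (G), (H), (D) and (R) cannot exclude this. For example, they hold for $F_\R(t)=(1,\ \xi+\log|t|)$ with any real $\xi$, and by Baire's theorem there are $\xi$ for which $\xi+\log|t|$ is a Liouville number for every integer $t\neq0$. A result valid at all large heights on one fibre must therefore use arithmetic information about the periods themselves.

\end{document}
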